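# The Complexity of Min-Max Optimization in Fixed Dimension and at Constant Precision

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-order Nash equilibria of smooth min-max problems with product constraints. Existing PPAD-hardness results need both the dimension $d$ and the inverse precision $1/\epsilon$ to grow. We show that either one suffices.

First, the problem is PPAD-complete with three variables in total. This is optimal for black-box reductions, which we prove cannot establish PPAD-hardness with two variables. For symmetric problems, finding any equilibrium, symmetric or not, is PPAD-complete with two variables per player and easy with one.

Second, on Euclidean unit balls the problem is PPAD-complete for $1$-smooth objectives and an absolute constant $\epsilon$. Its randomized query complexity is $(1/\epsilon)^{\Theta(d)}$ for every $d\ge2$ and every $\epsilon$ below an absolute constant.

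## 1 Introduction

This paper concerns local solutions of

$$\min_{x\in\mathcal X}\max_{y\in\mathcal Y} f(x,y),$$

for compact convex sets $\mathcal X\subseteq\mathbb R^{d_x}$ and $\mathcal Y\subseteq\mathbb R^{d_y}$. We call $f$ *normalized* if $|f|\le1$ and both $f$ and $\nabla f$ are $1$-Lipschitz in the Euclidean norm.

**Definition 1.1.** A feasible pair $(x^*,y^*)$ is an *$\epsilon$-first-order Nash equilibrium*, or *$\epsilon$-equilibrium*, if for all feasible $(x,y)$,

$$\langle x-x^*,\nabla_xf(x^*,y^*)\rangle\ge-\epsilon,\qquad \langle y-y^*,\nabla_yf(x^*,y^*)\rangle\le\epsilon .$$

The problem is *symmetric* if $\mathcal X=\mathcal Y$ and $f$ is antisymmetric, meaning $f(x,y)=-f(y,x)$. Anagnostides, Panageas, Sandholm and Yan [APSY25] proved that finding an equilibrium with $x^*=y^*$ in a $d$-dimensional symmetric problem is PPAD-complete for $\epsilon=1/\mathrm{poly}(d)$.

Bernasconi and Castiglioni [BC26] then obtained PPAD-hardness with no restriction on the equilibrium. Their result was extended to quadratic objectives and two-team games [BCCH26a, APSY26], and to a lower bound of $2^{d^{\Omega(1)}}$ queries [BCCH26b]. In all these results both $d$ and $1/\epsilon$ grow. In fixed dimension, the strongest known hardness was for CLS [FGHS23, KPSZ26].

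### 1.1 Our results

The table compares our results with earlier work. All theorems refer to normalized objectives.

| Setting | Previously | This paper |
|---|---|---|
| Fixed $d_x,d_y\ge1$ with $d_x+d_y\ge3$ | CLS-hard | PPAD-complete |
| $d_x=d_y=1$ | CLS-hard | no black-box PPAD-hardness |
| Symmetric problems | PPAD-complete for growing $d$ | PPAD-complete for each $d\ge2$ |
| Precision needed for PPAD-hardness | $1/\mathrm{poly}(d)$ | absolute constant |
| Queries | at least $2^{d^{\Omega(1)}}$ at $\epsilon=1/\mathrm{poly}(d)$ | $(1/\epsilon)^{\Theta(d)}$ |

**Fixed dimension.** Here the domains are cubes and $\epsilon$ is given in binary.

**Theorem 1.2.** For all fixed $d_x,d_y\ge1$ with $d_x+d_y\ge3$, computing an $\epsilon$-equilibrium is PPAD-complete.

The reduction is black-box, and for such reductions three variables are necessary.

**Theorem 1.3.** There is no black-box reduction from End-of-Line to computing an $\epsilon$-equilibrium with $d_x=d_y=1$.

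**Symmetric min-max optimization.** In the setting of [APSY25] we find the exact threshold, without requiring a symmetric output.

**Theorem 1.4.** Computing an arbitrary $\epsilon$-equilibrium of a symmetric problem on $[-1,1]^d\times[-1,1]^d$ is PPAD-complete for every fixed $d\ge2$. It takes polynomial time for $d=1$.

**Constant precision.** On a unit ball, gradient descent finds an approximate stationary point of a minimization problem with a number of queries independent of the dimension. For min-max problems, exhaustive search is optimal up to the constant in the exponent.

**Theorem 1.5.** There is an absolute constant $\epsilon_0>0$ such that the following hold when $\mathcal X=\mathcal Y$ is the unit ball of $\mathbb R^d$.

1. Computing an $\epsilon_0$-equilibrium, with $d$ part of the input, is PPAD-complete, even for symmetric problems.
2. For all $d\ge2$ and $\epsilon\le\epsilon_0$, the number of queries to $(f,\nabla f)$ needed to find an $\epsilon$-equilibrium is $(1/\epsilon)^{\Theta(d)}$, for both deterministic and randomized algorithms.

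Remark 4.5 transfers the hardness to the hypercube. Our objectives are not quadratic, so these theorems do not subsume the results on team games.

### 1.2 Further related work

Our reductions use the hard instance twice. An outer copy guides the construction, and an inner copy hides critical points that topology does not let us remove. This idea comes from [BC26], with a precursor in [FGHS23]. The construction in [BC26] uses polynomially many copies of a high-dimensional gadget. We replace it with geometric constructions.

Several ingredients have classical origins. Creating objects in pairs and cancelling them along a shifted matching is the Eilenberg–Mazur swindle. Lemma 3.4 is a form of the hardness of planar Brouwer problems [HPV89, CD09]. The reconnection in Lemma 3.5 resembles the bypass move of contact topology [Hon00]. Section 4 uses vector fields supported on tubes, following [HPV89], and separates the tubes with codes, following [Rub16]. The bars in Section 3.4 are one-dimensional persistence pairs [ELZ02], and the passage from reductions to propositional proofs follows [BM04].

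## 2 Preliminaries

**Notation.** Norms are Euclidean or operator norms, and we identify $\mathbb R^2$ with $\mathbb C$. The step function $\sigma$ equals $0$ on $(-\infty,0]$, $3t^2-2t^3$ on $[0,1]$, and $1$ on $[1,\infty)$.

**Input model.** The objective is given by a polynomial-time machine that approximates $f$ and $\nabla f$ to any requested precision. Normalization and antisymmetry are promises. Equilibria are obtained from approximate fixed points of projected gradient descent/ascent. That map is Lipschitz and efficiently computable, so all our problems lie in PPAD [EY10, Proposition 2; DSZ21].

**End-of-Line.** Let $N=2^n$. An instance consists of circuits $S,P$ mapping $\{0,\dots,N-1\}$ to itself, with $P(0)=0\ne S(0)$. Its edge set is

$$E=\{(v,w):S(v)=w,\ P(w)=v\},$$

with loops allowed. No edge enters $0$. A *solution* is a vertex with no outgoing edge, or a nonzero vertex with no incoming edge. Finding one is PPAD-complete [Pap94]. We assume that $0$ is not a solution. The following folklore bound is proved in Appendix A.

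**Lemma 2.1.** Finding a solution with probability $2/3$ requires $\Omega(N)$ queries to $S$ and $P$.

**Tame maps.** Each construction has a scale $K\ge2$. Constants in $O(\cdot)$ are absolute. A $C^1$ map is *tame* if, on the bounded domain where it is used:

- its value, its derivative and the Lipschitz constant of its derivative are at most $K^{O(1)}$;
- its value and derivative at a point are determined by $O(1)$ queries to $S,P$, and can be approximated in polynomial time.

Tameness survives a bounded number of sums, products and compositions, and the gluing of pieces that agree to first order. Normalizing a tame objective costs a factor $K^{O(1)}$ in $\epsilon$.

We will attach regions to solutions so that a solution can be recovered from any point of its region, in polynomial time and with $O(1)$ queries. Points of these regions are called *revealing*.

## 3 Complexity in fixed dimension

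Throughout this section $K=N$.

### 3.1 From deformations to hard objectives

A function on a plane, sphere or other fixed manifold will be called a *picture*. A picture $F$ is *regular* at a point if $|F|+\|\nabla F\|\ge K^{-O(1)}$ there.

**Definition 3.1.** A *deformation* $F_0\rightsquigarrow F_1$ is a tame map $(t,\xi)\mapsto F_t(\xi)$, for $t\in[0,1]$, such that $F_t$ is regular at $\xi$ unless $(t,\xi)$ is revealing.

Deformations can be reversed. A bounded number of them can be concatenated after reparametrizing time by $\sigma$.

Our plan is to display the pictures of a deformation on concentric spheres. On the unit sphere of $\mathbb R^{d_x+d_y}$, let

$$\ell(\omega)=\langle e,\omega\rangle,\qquad q(\omega)=\|\omega_x\|^2-\|\omega_y\|^2,$$

where $e$ is a unit vector.

**Lemma 3.2.** Suppose $\ell\rightsquigarrow q$. Let $\mathcal X,\mathcal Y$ be fixed compact convex sets containing the balls of radius $4$ about the origin. Then there are a tame $f$ and an $\epsilon=K^{-O(1)}$ such that every $\epsilon$-equilibrium is revealing. If all the pictures are antisymmetric, so is $f$.

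*Proof.* Choose $\delta=K^{-O(1)}$, at most $1/4$, such that $|F_t|+\|\nabla F_t\|\ge2\delta$ at non-revealing points. Let $s(\tau)=(3\tau-\tau^3)/2$ on $[-1,1]$ and $s(\tau)=\operatorname{sign}\tau$ elsewhere. Then $s'\ge1$ when $|\tau|\le1/2$, and $|s|\ge1/2$ otherwise.

Write $p=(x,y)=r\omega$ with $\|\omega\|=1$, and set

$$H=s\big(F_{\sigma(r-2)}(\omega)/\delta\big),\qquad f=(1-\sigma(r-1))\langle e,p\rangle+\sigma(r-1)\,rH .$$

This function is tame, and it inherits antisymmetry because $s$ is odd. Let $p$ be an $\epsilon$-equilibrium. If $r\le3$, all unit moves are feasible, so $\|\nabla f\|\le2\epsilon$.

*Case $r\le2$.* Here $H=s(\ell/\delta)$, and

$$\partial_e(rH)=\ell\, s(\ell/\delta)+s'(\ell/\delta)(1-\ell^2)/\delta\ge\delta/4 .$$

Indeed, both terms are nonnegative. The first is at least $\delta/4$ if $|\ell|\ge\delta/2$, and the second is at least $1$ otherwise. Differentiating the cutoff contributes $\sigma'(r-1)\,r\ell(H-\ell)\ge0$. Thus $\partial_ef\ge\delta/4$, which is impossible for small $\epsilon$.

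*Case $2\le r\le3$.* If $|F|\ge\delta$, then $|\partial_rf|=1$. Otherwise, at a non-revealing point, $\|\nabla F\|\ge\delta$. The spherical part of $\nabla f$ then has norm at least $s'(F/\delta)$, so $s'(F/\delta)\le2\epsilon$. It follows that $|H|\ge1/2$ and $|\partial_rf|\ge1/2-K^{O(1)}\epsilon$. Hence $p$ must be revealing.

*Case $r\ge3$.* Let $Z$ denote differentiation along $(x,-y)$. Deviating to $0$ shows that $Zf\le2\epsilon$. But $Zr=rq$ and $Zq=2(1-q^2)$, so, as in the first case,

$$Zf=r\big(q\,s(q/\delta)+2s'(q/\delta)(1-q^2)/\delta\big)\ge\delta/4 .\qquad\square$$

### 3.2 PPAD-completeness with three variables

On $S^2$, the zero set of $\ell$ is one circle and that of $q$ is two circles. We must therefore create a circle, with singularities occurring only at revealing points.

An object is *fixed* if it does not depend on the instance. We use finitely many fixed functions that are specified by explicit formulas in some places and by $C^1$-open conditions elsewhere. These can be taken tame, by approximating them with rational polynomials and gluing with piecewise polynomial cutoffs. They are hard-wired into the reduction.

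**Lemma 3.3.** Let $F_0,F_1$ be fixed, everywhere regular pictures on the sphere or the plane, and suppose an ambient isotopy carries $\{F_0>0\}$ to $\{F_1>0\}$. In the planar case, suppose that outside a compact subset of an open box the pictures agree and the isotopy is trivial. Then $F_0\rightsquigarrow F_1$, with no change outside the box.

*Proof.* Transport $F_0$ along the isotopy, then interpolate linearly to $F_1$. During the interpolation the two functions have the same signs, and their gradients on the common zero set point the same way. So every picture is regular, uniformly by compactness. Regularity is $C^1$-open, so the family can be made tame as above. $\square$

The inner copy of the instance lets us unwind a loop in the circle.

**Lemma 3.4.** There is a tame $G:[0,1]^2\to\mathbb C$ with $|G|\le1$ such that:

- $G(a,0)=e^{2\pi i\sigma(a)}$ and $G(a,1)=1$;
- $G=1$ and $\partial_aG=0$ for $a\in\{0,1\}$;
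- $|G|=1$ except at revealing points.

*Proof.* For $b,\tau\in[0,N]$, define

$$\Theta(b,\tau)=\sigma(b)+\sum_{(v,w)\in E}\Big[\sigma\big(b-v-(w-v)\sigma(\tau-v)\big)-\sigma(b-v)\Big].$$

The term of $(v,w)$ is an integer with zero gradient unless $\tau\in(v,v+1)$, $b\in(v,v+1)$ or $b\in(w,w+1)$. So at most three edges affect $e^{2\pi i\Theta}$ at a given point, and this map is tame. At $b=0$ and $b=N$, the value of $\Theta$ is $0$ and $1$ respectively, and $\partial_b\Theta=0$. Moreover,

$$\Theta(b,0)=\sigma(b),\qquad \Theta(b,N)=\sum_v\big(\mathbf 1_{v=0}+\operatorname{indeg}v-\operatorname{outdeg}v\big)\,\sigma(b-v).$$

Only solutions have nonzero coefficients in the last sum.

Put $b=Na$ and concatenate three homotopies. First move the phase linearly from $\sigma(a)$ to $\sigma(b)$. Then follow $e^{2\pi i\Theta(b,\tau)}$. Finally, interpolate linearly in $\mathbb C$ to $1$. The modulus can drop only in the last stage, and only where $\lfloor b\rfloor$ is a solution. $\square$

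We use this to reconnect curves. In polar coordinates $(\rho,\varphi)$, give the ray $\varphi=j\pi/3$ the label $j\in\mathbb Z_6$.

**Lemma 3.5.** Let $F$ be a fixed regular planar picture equal to $\sin3\varphi$ for $1\le\rho\le2$. Suppose its zero set in the unit disc consists of three arcs joining 0–3, 1–2 and 4–5. Then $F\rightsquigarrow F'$, with no change outside the annulus, for a fixed regular $F'$ whose zero set in $\{\rho\le2\}$ consists of three arcs joining 4–1, 5–0 and 2–3.

*Proof.* On the annulus use

$$F_t=\operatorname{Im}\big(e^{3i\varphi}G(\rho-1,1-t)\big).$$

This agrees with $F$ to first order on the boundary, and $|F_t|+|\partial_\varphi F_t|\ge|G|$. The last picture is $\sin(3\varphi+2\pi\sigma(\rho-1))$. Its zero arcs join the inner point $j$ to the outer point $j-2$. $\square$

The outer copy of the instance now creates a single circle. Let

$$\beta(\xi)=2\sigma(\|\xi\|^2)-1,\qquad D(\xi)=\xi_2\,\beta(\xi-(0,2)).$$

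Multiplication by a translate of $\beta$ reverses the sign on a disc. Thus $D$ is the picture $\xi_2$ with a negative disc added in the upper half-plane.

**Proposition 3.6.** There is a deformation $\xi_2\rightsquigarrow D$ that equals $\xi_2$ outside $[-4,4]^2$ and is $O(1)$ inside.

*Proof.* We first create two discs. Complete the picture of Lemma 3.5 outside the annulus as follows. Join 1–2 and 4–5 by outer arcs, continue 0 and 3 along the horizontal axis, and let the picture equal $\xi_2$ far away. Its zero set is a line with one circle on each side. After the deformation, the zero set is a single curve, visiting $0,5,4,1,2,3$ in this order.

An embedded arc in a disc is isotopic, relative to the boundary, to any other arc with the same ends. So scaling and Lemma 3.3 give

$$\xi_2\ \rightsquigarrow\ \xi_2\,\beta(\xi-(0,2))\,\beta(\xi-(0,-2)),\tag{1}$$

supported in $B=(-2,2)\times(-4,4)$.

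Let $B_v=B+(4v,0)$. Starting from $\xi_2$, perform three stages.

1. *Create.* Apply (1) in every $B_v$ such that $v$ has an outgoing edge.
2. *Move.* For all $(v,w)\in E$ simultaneously, move the center of the lower factor $\beta$ of $v$ along
$$(4v,-2)\to(4v,-2-4w)\to(4w,-2-4w)\to(4w,-2).$$
3. *Cancel.* Reverse (1) in every $B_v$ such that $v$ has both an incoming and an outgoing edge. Leave $B_0$ alone. Every other $v$ is a solution. In its box, which we declare revealing, interpolate linearly to $\xi_2$.

On the three legs of stage 2, the moving discs occupy distinct columns, distinct rows and distinct columns, respectively. Hence centers stay at least $4$ apart and at least $2$ from the axis, and the pictures are regular. Rounding a coordinate identifies the only relevant edge, so the family is tame.

After stage 2, the box $B_v$ has an upper disc exactly when $v$ has an outgoing edge, and a lower disc exactly when it has an incoming edge. So stage 3 is well defined and ends at $D$.

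Finally, replace each picture $F_t(\xi)$ by $F_t(R\xi)/R$ with $R=8N$. Append the family $D(R\xi)/R$ with $R$ decreasing to $1$. This gives the stated support and bound. $\square$

*Proof of Theorem 1.2.* Let $(d_x,d_y)=(2,1)$. Transfer each picture $F$ of Proposition 3.6 to $S^2$ as $\omega_3F(\omega_1/\omega_3,\omega_2/\omega_3)$ for $\omega_3>0$, and as $\omega_2$ elsewhere. It differs from $\omega_2$ only in a fixed compact part of the open hemisphere. We therefore get a deformation starting at $\ell=\omega_2$.

The negative set of its last picture consists of two discs with disjoint closures, and so does the negative set of $q$. Lemma 3.3 gives $\ell\rightsquigarrow q$. Lemma 3.2 then yields a reduction with $\epsilon=2^{-O(n)}$.

Negating $f$ and exchanging the players covers $(1,2)$. Dummy variables cover larger dimensions. $\square$

### 3.3 Symmetric problems

For $d=2$ we repeat the three stages, with zeros of a complex function in place of discs. Fix $W:\mathbb C\to\mathbb C$ such that:

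- $W=1$ if $|\xi_1|\ge1$ or $\xi_2\ge1$;
- $W=e^{2\pi i\sigma((\xi_1+1)/2)}$ if $\xi_2\le-1$;
- $W(\xi)=\xi$ near $0$, and $W$ has no other zero.

Such a function exists because the prescribed values wind once along the boundary of $[-1,1]^2$. The product

$$W_2(\xi)=W(\xi-(0,2))\,\overline{W(\xi-(0,-2))}$$

equals $1$ outside a compact subset of $B$. The following analogue of (1) is proved in Appendix A.

**Lemma 3.7.** On $\mathbb R^2\times S^1$ there is a deformation $\cos\theta\rightsquigarrow\operatorname{Re}\big(\overline{W_2(\xi)}e^{i\theta}\big)$, supported in $B\times S^1$, whose pictures change sign under $\theta\mapsto\theta+\pi$.

*Proof of Theorem 1.4.* For $d=1$, let $g(x)=\partial_xf(x,x)=-\partial_yf(x,x)$. If $g(-1)\ge0$ or $g(1)\le0$, the corresponding corner is an equilibrium. Otherwise bisection finds an approximate zero of $g$, which gives a symmetric approximate equilibrium.

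For hardness it suffices to treat $d=2$. Put $z=(x+y)/\sqrt2$ and $u=(x-y)/\sqrt2$, viewed in $\mathbb C$. Antisymmetry means being odd in $u$. For a complex function $V$ on the closed unit disc, consider the antisymmetric picture

$$F_V=\operatorname{Re}\big(\overline{V(z)}\,u\big)$$

on $S^3$. It is linear for $V=1$, and equals $q$ for $V=2z$. For tame $V$ it is regular in two situations.

- Suppose $|V(z)|\ge K^{-O(1)}$. Rotating $u$ gives $|F_V|+\|\nabla F_V\|\ge|V||u|$. Moving $u$ in the direction of $V$, projected to the tangent space, gives $\|\nabla F_V\|\ge|V|-K^{O(1)}|u|$. One of these bounds is at least $K^{-O(1)}$.
- Suppose $|z|\le1/2$ and the Jacobian of $V$ has least singular value at least $K^{-O(1)}$. In the coordinates $u=\sqrt{1-|z|^2}\,e^{i\theta}$, the picture is a fixed positive factor times $\operatorname{Re}(\overline Ve^{i\theta})$. The norm of the $z$-gradient of the latter is at least that singular value.

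Set $\xi=Rz$ with $R=100N$, and start from $V=1$. Run the three stages of Proposition 3.6, with Lemma 3.7 in place of (1). Upper discs become factors $W$ of $V$, and lower discs become factors $\overline W$.

Each factor differs from $1$ on a vertical half-strip, so we make two adjustments. The horizontal legs are traversed one at a time, with edge $(v,w)$ using the $v$th of $N$ time slots. In stage 3, we interpolate $V$ to $1$ on the whole column of each solution, and declare that column revealing.

At any point at most four factors differ from $1$: an upper one, a lower one waiting to move, a lower one that has arrived, and the moving one. So the family is tame. Its zeros are separated, nondegenerate and contained in $\{|z|<1/4\}$. The two criteria therefore give regularity wherever Lemma 3.7 is not in use and the point is not revealing.

We end at $V=W(Rz-(0,2))$. Translate the zero to the origin and decrease $R$ to $1$. The function $W(z)/(2z)$ extends without zeros to the disc, so it has a logarithm. Scaling this logarithm to $0$ leads to $V=2z$.

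We have obtained $\ell\rightsquigarrow q$ through antisymmetric pictures, and Lemma 3.2 applies. $\square$

### 3.4 The case of two variables

A *black-box reduction* assigns to every End-of-Line instance a normalized $f$ on $[0,1]^2$, and uses a precision $\epsilon=\epsilon(N)\ge2^{-\mathrm{polylog}N}$. For each point with $\mathrm{polylog}N$ bits, it provides decision trees that make $\mathrm{polylog}N$ queries to $S,P$ and do the following:

- approximate $f$ and $\nabla f$ to any given $\mathrm{polylog}N$ number of bits;
- output a vertex, which is a solution whenever the point is an $\epsilon$-equilibrium.

We show that with two variables, the existence of an equilibrium follows from a minimal-counterexample argument that involves no counting. The pigeonhole principle has no such proof.

Consider injective real sequences $g_0,\dots,g_T$ indexed by $-1,\dots,M+2$, and signs $s_t(j)\in\{+,-\}$ for $0\le j\le M+1$. Call the positions $0,\dots,M$ *inner*.

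**Lemma 3.8.** The following conditions are contradictory.

- **(C1)** The three other entries are constant in time, with $g(-1)<g(M+1)<\text{all inner entries}<g(M+2)$, and $s_t(M+1)=+$. Each step changes at most one entry, and the order of at most one pair of entries.
- **(C2)** If an inner $j$ is a local extremum of $g_t$ or $g_{t+1}$, then $j$ and its inner neighbors have one common sign at times $t$ and $t+1$. The difference $g_{t+1}(j)-g_t(j)$ is zero or has that sign.
- **(C3)** Inner local extrema have sign $-$ at time $0$ and sign $+$ at time $T$.

*Proof.* Call $(b,c)$ a *bar* of $g$ if there are positions $a,b,c,d$, in increasing or decreasing order, such that

$$g(a)<g(c)<g(b)<g(d)$$

and all entries strictly between positions $a$ and $d$ lie in $[g(c),g(b)]$. Then $b$ is a local maximum and $c$ is a local minimum. The *length* of the bar is $g(b)-g(c)$. The bar is *shrinking* if $(b,c)$ has signs $(-,+)$, *growing* if it has signs $(+,-)$, and *mixed* in either case.

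At time $0$, the largest inner entry and position $M+1$ form a shrinking bar. Choose a mixed bar of minimum length over all times.

We claim that a shrinking bar of this length at time $t<T$ is still a bar at time $t+1$. By (C2) it is then shrinking and no longer than before. By induction it survives until time $T$, contradicting (C3). The same claim, with time and signs reversed, carries a growing bar back to time $0$, where (C3) forbids it.

To prove the claim, assume by reflection that $a<b<c<d$. Entry $b$ does not rise and entry $c$ does not fall. If the bar is destroyed, then $b$ or $c$ changes order with another position in $[a,d]$. The two positions that change order are inner, and their values are consecutive both before and after the step.

They cannot be $b$ and $c$, since these would then be neighbors with different signs. Negating values and signs exchanges the roles of $b$ and $c$. So we may assume that $b$ changes order with some $k\ne c$. Also $k\ne a$, since $g(c)$ lies between $g(a)$ and $g(b)$.

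*Case $k=d$.* Entry $d$ has fallen just below entry $b$. At time $t+1$, let $d'$ be the first position after $d$ whose value is outside $[g(c),g(b)]$. Its value is below $g(c)$, since otherwise $(b,c)$ survives. Then $(d,c)$ is a bar, witnessed by $d'$ and $b$. By (C2), $d$ has sign $-$. This is a shorter mixed bar, a contradiction.

*Case $a<k<d$.* Entry $k$ is now just above entry $b$. If $k>c$, the bar survives with $k$ in place of $d$. So $k<c$, and $(k,c)$ is a bar at time $t+1$. If $k$ has sign $-$, it did not rise, and this is a shorter mixed bar. Thus $k$ has sign $+$ and is not adjacent to $b$.

Let $v$ be the position of the lowest entry strictly between $b$ and $k$. Then $g(v)>g(c)$. At time $t$, the pair $(k,v)$ is a bar. Its high witness is $b$. Its low witness is the first position beyond $k$, moving away from $b$, with value below $g(v)$; this position lies in $[a,c]$. In the same way, $(b,v)$ is a bar at time $t+1$.

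Both bars are shorter than the chosen one. Since $v$ keeps its sign while $b$ and $k$ have opposite signs, one of them is mixed. This is again a contradiction. $\square$

*Proof of Theorem 1.3.* Suppose a reduction exists. Let $M=\lceil100/\epsilon\rceil$ and $h=1/M$. Use the grid $(ih^2,jh)$, with $0\le i\le M^2$ and $0\le j\le M$. Compute $A(i,j)$ within $h^4$ of $f(ih^2,jh)$, rounded so that $A(i,j)/h^6$ is an integer congruent to $j$ modulo $M+1$.

Start with $g_0(j)=A(0,j)$. In round $i$, move each entry $j$ in turn from $A(i,j)$ to $A(i+1,j)$, visiting all odd multiples of $h^6/2$ in between. Pad each move to a common duration with idle steps. Assign the final time to round $M^2$. During round $i$, let $s_t(j)$ be the sign of an approximation to $\partial_xf(ih^2,jh)$ with error at most $h$. Adding the three constant entries gives (C1).

During round $i$ we have $|g_t(j)-f(ih^2,jh)|\le2h^2$. Hence the difference quotients between neighboring inner entries approximate $\partial_yf$ within $5h$. At an extremum with $0<j<M$, this gives $|\partial_yf|\le5h$. An extremum at $j=0$ or $j=M$ is a maximum, and gives the corresponding one-sided bound. So the maximizer's condition in Definition 1.1 holds at every inner extremum.

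If the grid point of such an extremum is not an $\epsilon$-equilibrium, then $|\partial_xf|>\epsilon\ge100h$ there. The derivative is negative if $x=0$ and positive if $x=1$. Smoothness now gives (C2) and (C3) for that extremum.

We turn this into a propositional refutation. Take variables $X_{vw}$ and axioms saying that they describe a bijection from $\{0,\dots,N-1\}$ to $\{1,\dots,N-1\}$. Interpret $S$ as the bijection and $P$ as its inverse.

Each instance of (C1)–(C3) involves $O(1)$ grid points. Branch over their evaluation trees, their output trees, and the neighbors of the vertices output. There are $2^{\mathrm{polylog}N}$ branches. Each branch either contradicts an axiom or is a partial matching. In the second case it extends to an End-of-Line instance in which the output vertices are not solutions. The grid points are then not equilibria, so the condition holds on that branch. Thus every instance of (C1)–(C3) has a constant-depth Frege derivation of size $2^{\mathrm{polylog}N}$.

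The proof of Lemma 3.8 uses only first-order reasoning and induction on finitely many formulas. Their quantifiers range over times, positions and values, and each range has size $2^{\mathrm{polylog}N}$. The Paris–Wilkie translation [PW85] turns such a proof into a constant-depth Frege proof of size polynomial in the ranges. Substituting the decision trees for its atoms refutes the bijection axioms in constant depth and size $2^{\mathrm{polylog}N}$.

However, constant-depth Frege refutations of these axioms require size $2^{N^{\Omega(1)}}$ [PBI93, KPW95]. $\square$

## 4 Complexity at constant precision

Both parts of Theorem 1.5 follow from one reduction.

**Theorem 4.1.** For every $d\ge2$, End-of-Line on $2^n$ vertices reduces to finding an $\epsilon$-equilibrium of a normalized function on two $d$-dimensional unit balls, with $\epsilon=2^{-O(1+n/d)}$. Each evaluation, and the recovery of a solution, uses $O(1)$ queries to $S,P$.

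Section 3.2 covers $d\in\{2,3\}$, since Lemma 3.2 allows balls. After adding a dummy variable if necessary, we may assume $d=2m+2$ with $m\ge1$.

We will build a function whose critical points lie on spheres indexed by vertices. A gadget then removes every sphere that does not belong to a solution.

### 4.1 Strands

The next lemma is proved in Appendix A. It fixes the scale $K$ for this section.

**Lemma 4.2.** There are points $p_0=0,p_1,\dots,p_{N-1}\in\mathbb R^m$ of norm at most $K=2^{O(1+n/m)}$ with the following property. In polynomial time one can compute $p_v$ from $v$, and recover $v$ from any point within distance $5$ of $p_v$. In particular, the points are more than $10$ apart.

The *strand* of a pair $(v,w)$ is

$$c_{vw}(\lambda)=\big((1-\lambda)p_v,\ \lambda p_w\big)\in\mathbb R^{2m},\qquad 0\le\lambda\le1 .$$

We use the strands of the matchings $E$, $I=\{(v,v):0\le v<N\}$ and $I'=I\setminus\{(0,0)\}$.

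Since $\max(\lambda,1-\lambda)\ge1/2$, the strands of one matching are more than $5$ apart at each $\lambda$. A strand within distance $2$ of a given point can be found by decoding the block with the larger coefficient and querying the matching.

### 4.2 A gadget that removes a critical sphere

Let $e$ be the last coordinate vector of $\mathbb R^d$. The function $\|\xi\|^2\langle e,\theta\rangle$ on $\mathbb R^d\times S^{d-1}$ is critical on the whole sphere $\xi=0$. We modify it locally.

**Lemma 4.3.** There is a tame $\Gamma:\mathbb R^d\to\mathbb R^d$ such that:

1. $\Gamma(\xi)=\|\xi\|^2e$ for $\|\xi\|\ge1/4$, and $\|\Gamma(\xi)-\|\xi\|^2e\|\le1/8$ everywhere;
2. the gradient of $\langle\Gamma(\xi),\theta\rangle$ on $\mathbb R^d\times S^{d-1}$ has norm at least $K^{-O(1)}$ unless $\xi$ is revealing.

*Proof.* We first construct a vector field $V$ whose only non-revealing zero is the origin. Write $\xi=(z,t,a)\in\mathbb R^{2m}\times\mathbb R\times\mathbb R$, and let

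$$h(t)=\begin{cases}t,&t\ge-2,\\ (t+2)(t+3)-2,&-3\le t\le-2,\\ -t-5,&t\le-3.\end{cases}$$

For a matching $J$, define

$$\eta_{vw}=\big(z-c_{vw}(\sigma(-2-t)),\ h(t)+5\sigma(|a|-1)\big),$$

$$U_J=\sum_{(v,w)\in J}\big(1-\sigma(\|\eta_{vw}\|^2-1)\big)\,(\eta_{vw},-2).$$

At most one summand is nonzero. Fix a tame nonincreasing function $\kappa$ that equals $1$ for $a\le-1$, $1/(2+a)$ for $|a|\le1/2$, and $0$ for $a\ge1$. Set

$$V=e+\kappa(a)U_E+(1-\kappa(a))U_{I'} .$$

This field is tame, and it equals $e$ for $\|\xi\|\ge R:=K+12$.

If $|a|\ge1$, only one matching contributes. If $|a|\le1$, a nonzero summand requires $|h(t)|<\sqrt2$. The strand parameter is then $0$ or $1$, and the position of the strand depends only on the corresponding endpoint. So wherever $V\ne e$, we have

$$V=(\mu\eta,\,1-2\mu)$$

for a single vector $\eta$ and some $\mu\in[0,1]$. There are three possibilities.

- We have $|a|\ge1$, or the endpoint belongs to both matchings. Then $\mu=1$ or $\|\eta\|\ge1$, so $\|V\|^2\ge1/5$.
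- The endpoint belongs to $I'$ only. Then it is a solution, and $\xi$ is revealing.
- The endpoint belongs to $E$ only. Then it is the tail $0$, so $\eta=(z,t)$ and $\mu=\kappa(a)(1-\sigma(\|\eta\|^2-1))$.

In the last case, $V=\xi/(2+a)$ for $\|\xi\|\le1/2$. For $\|\xi\|\ge1/2$, either $\|\eta\|\ge1/4$, or $|a|\ge1/4$ and $\mu=\kappa(a)$. Both alternatives give $\|V\|\ge1/9$. Hence $\|V\|\ge1/9$ at every non-revealing $\xi$ with $\|\xi\|\ge1/2$.

Next we prescribe the length of the field. Let $b(\rho)=\rho+\sigma(\rho-1)(\rho^2-\rho)$, so that $b'\ge1$. Fix a positive tame function $\nu$, constant near $0$, with $\nu(s)\ge s$ everywhere and $\nu(s)=s$ for $s\ge1/10$. Define

$$\Gamma_0(\xi)=\begin{cases}\xi,&\|\xi\|\le1/2,\\ b(\|\xi\|)\,V/\nu(\|V\|),&\|\xi\|\ge1/4.\end{cases}$$

The formulas agree on the overlap.

The gradient of $\langle\Gamma_0,\theta\rangle$ has components $(D\Gamma_0)^\top\theta$ and $\Gamma_0-\langle\Gamma_0,\theta\rangle\theta$. For $\|\xi\|\le1/2$, the first has norm $1$.

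Near any other non-revealing point, $\|\Gamma_0\|=b(\|\xi\|)$. If the second component has norm at most $\delta$, then $\theta$ is within $O(\delta)$ of $\pm\Gamma_0/\|\Gamma_0\|$. Since

$$(D\Gamma_0)^\top\Gamma_0/\|\Gamma_0\|=\nabla\|\Gamma_0\|$$

has norm $b'\ge1$, the first component has norm at least $1-K^{O(1)}\delta$.

Finally, take $\Gamma(\xi)=\Gamma_0(4R\xi)/(4R)^2$. On the ball of radius $1/4$, both $\Gamma$ and $\|\xi\|^2e$ have norm at most $1/16$. Outside it they agree. $\square$

### 4.3 Definition of the objective

Write $x=r\theta$ with $\|\theta\|=1$. Place the strands in $y$-space by appending two zero coordinates, and use the parameter $\lambda=\sigma(6-r)$. They move only for $5\le r\le6$. Let

$$\psi(r)=\begin{cases}4-(r-4)^2,&r\le5,\\ 13-2r,&5\le r\le6,\\ (r-7)^2,&r\ge6.\end{cases}$$

Its critical points are $4$ and $7$. Let $\psi_0$ equal $13-2r$ for $r\le6$ and $\psi$ for $r\ge6$. Its only critical point is $7$.

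We define $g_+(y,r)$ from the strands of $E$, and $g_-(y,r)$ from the strands of $I$. Within distance $\sqrt2$ of a strand $c$ of the relevant matching, put $\xi=y-c$ and $s=\sigma(\|\xi\|^2-1)$. Elsewhere put $s=1$. Set

$$g_+=(1-s)\big(\psi(r)+\|\xi\|^2\big)+s\,(4r+20),$$

$$g_-=(1-s)\big(\psi(r)-\|\xi\|^2\big)+s\,(4r-40).$$

There is one exception: on the strand $(0,0)$ of $I$, which stays at $y=0$, use $\psi_0$ in place of $\psi$. Now define

$$k_\pm=13\pm2r-50\|y\|^2(5-r^2),$$

$$f_\pm=(1-\sigma(r-1))\,k_\pm+\sigma(r-1)\,g_\pm-\max(0,\|y\|-K-2)^2,$$

$$f_0=\alpha f_++(1-\alpha)f_-,\qquad \alpha=\tfrac12(1+\langle e,\theta\rangle).$$

For $r\le1$ we have

$$\alpha k_++(1-\alpha)k_-=13+2\langle e,x\rangle-50\|y\|^2(5-\|x\|^2).$$

So $f_0$ has no singularity at $x=0$, and it is tame.

The *tail site* of a vertex $v$ is the point $(y,r)=((p_v,0),7)$. The *head site* of a vertex $w\ne0$ is $((0,p_w),4)$.

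**Lemma 4.4.** There is a $\delta=K^{-O(1)}$ with the following property. If $r\le8$, $\|y\|\le K+3$ and $\|\nabla f_0\|\le\delta$, then $(y,r)$ is within distance $1/2$ of a site.

*Proof.* Call a quantity *small* if its norm is at most $K^{O(1)}\delta^{\Omega(1)}$. We make a bounded number of such estimates, so a suitable $\delta$ makes all of them less than any given constant.

If $r\le1$, then $\langle\nabla_yf_0,y\rangle\le-400\|y\|^2$, so $y$ is small. But then $\nabla_xf_0=2e+100\|y\|^2x$ is not small. Hence $r\ge1$.

On $[1,8]$ we have $4r-40\le\psi-2$, $\psi+2\le4r+20$ and $\psi'\ge-2$. The same bounds hold for $\psi_0$. Near a strand, they give

$$\pm\langle\nabla_yg_\pm,\xi\rangle\ge2(1-s)\|\xi\|^2.\tag{2}$$

The derivative of $g_\pm$ in $r$, with $\xi$ held fixed, is

$$(1-s)\psi'+4s,\quad\text{which is at least 1 when } s\ge1/2.\tag{3}$$

The spherical part of $\nabla_xf_0$ has norm $|f_+-f_-|\sqrt{\alpha(1-\alpha)}/r$. So either $\min(\alpha,1-\alpha)$ is small or $f_+-f_-$ is small.

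*Case 1: $\min(\alpha,1-\alpha)$ is small.* Then the $(y,r)$-gradient of $f_+$ or of $f_-$ is small.

Suppose first that $1\le r\le2$. The derivative $\partial_rf_\pm$ is a convex combination of $\partial_rk_\pm$ and $\partial_rg_\pm$, plus $\sigma'(r-1)(g_\pm-k_\pm)$. Also $\psi'\ge4$ in this range.

- For $f_+$, both derivatives are at least $2$, and $g_+\ge k_+$. Indeed, if $\|y\|\ge1$, then $k_+\le-33$ and $g_+\ge-5$. If $\|y\|\le1$, then $g_+=4r+20$ because no edge enters $0$. So $\partial_rf_+\ge2$.
- For $f_-$ with $\|y\|^2\ge3/2$, both derivatives are at least $1$, using (3) on the exceptional strand. Also $k_-\le-64$ and $g_-\ge-36$. So $\partial_rf_-\ge1$.
- For $f_-$ with $\|y\|^2\le3/2$, inequality (2) gives $\langle\nabla_yf_-,y\rangle\le-\|y\|^2$, so $y$ is small. Since $f_-(0,r)=13-2r$, the derivative $\partial_rf_-$ is close to $-2$.

Each possibility is a contradiction, so $r\ge2$.

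Away from the strands, $\partial_rf_\pm=4$. Near a strand, (3) forces $s<1/2$, and then (2) forces $\xi$ to be small. Now (3) shows that $\psi'(r)$ is small, or $\psi_0'(r)$ on the exceptional strand. So $r$ is close to $4$ or $7$, and only $7$ is possible on the exceptional strand. The point is therefore close to a site.

*Case 2: $f_+-f_-$ is small.* We have

$$f_+-f_-=4r\,(1-\sigma(r-1))+\sigma(r-1)(g_+-g_-).$$

Near the exceptional strand with $r\le5$, we have $g_+=4r+20\ge g_-+1$. Everywhere else,

$$g_+\ge\psi+\min(1,\Delta_E^2),\qquad g_-\le\psi-\min(1,\Delta_I^2),$$

where $\Delta_J$ is the distance from $y$ to the strands of $J$.

Thus both terms of $f_+-f_-$ are nonnegative, and hence both are small. It follows that $r$ is at a small distance from $[2,8]$, that we are not in the exceptional situation, and that $\Delta_E$ and $\Delta_I$ are small.

By tameness, both $\partial_rf_+$ and $\partial_rf_-$ differ from $\psi'(r)$ by a small amount. So $\psi'(r)$ is small. Since $y$ is close to a strand of $E$, the point is close to a site. $\square$

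### 4.4 Completing the reduction

*Proof of Theorem 4.1.* Let $(c,r_*)$ be the tail site of a vertex with an outgoing edge, or the head site of a vertex with an incoming edge. Strands of both $E$ and $I$ pass through it. With $\xi=y-c$, on the region $\|\xi\|\le1$, $|r-r_*|\le1$ we have exactly

$$f_0=\psi(r)+\|\xi\|^2\langle e,\theta\rangle .$$

These regions are disjoint. Obtain $f$ by adding, on each of them,

$$\big(1-\sigma(2|r-r_*|-1)\big)\,\big\langle\Gamma(\xi)-\|\xi\|^2e,\ \theta\big\rangle .$$

The result is tame.

Let $\mathcal X=\mathcal Y$ be the ball of radius $K+8$, and consider an $\epsilon$-equilibrium for a sufficiently small $\epsilon=K^{-O(1)}$. If $r\ge8$, then $\langle\nabla_xf,x\rangle\ge16$. If $\|y\|\ge K+3$, then $\langle\nabla_yf,y\rangle\le-2$. Deviating to $0$ rules out both. Hence all unit moves are feasible, and $\|\nabla f\|\le2\epsilon$.

Suppose the point lies in a modified region. If $|r-r_*|\ge1/2$, then $|\partial_rf|\ge1-3/8$, which is impossible. Otherwise $f=\psi(r)+\langle\Gamma(\xi),\theta\rangle$, and $\xi$ is revealing by Lemma 4.3.

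If the point lies in no modified region, Lemma 4.4 places it near an unmodified site. The vertex of that site is a solution, and Lemma 4.2 recovers it.

Rescaling to unit balls and normalizing costs a factor $K^{O(1)}=2^{O(1+n/d)}$. $\square$

*Proof of Theorem 1.5.* Taking $d=\max(n,2)$ in Theorem 4.1 gives hardness at constant precision.

For symmetric problems, use

$$\hat f\big((x,x'),(y,y')\big)=f(x,y')-f(y,x')$$

on balls of radius $2(K+8)$, and then rescale. Replacing one block by $0$ is feasible, so all four blocks obey the bounds in the preceding proof. Unit moves are then feasible, and $\|\nabla f(x,y')\|\le2\epsilon$ as before.

For the query lower bound, Theorem 4.1 allows $n=\Omega(d\log(1/\epsilon))$ once $\epsilon_0$ is small enough. Lemma 2.1 then gives $(1/\epsilon)^{\Omega(d)}$ queries.

For the upper bound, an exact equilibrium exists by Brouwer's theorem. Every feasible point within $\epsilon/3$ of it is an $\epsilon$-equilibrium. So it suffices to query a net of size $O(1/\epsilon)^{2d}$. $\square$

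**Remark 4.5 (Hypercubes).** The proof works for any convex domains that contain the ball of radius $K+8$ and have radius $O(K)$. Let $a_1,\dots,a_k\in\{\pm1\}^d$, with $k=O(d^2)$, be an explicit four-wise independent family. Set $Lx=\frac1k\sum_ix_ia_i$, so that $\|L\|=k^{-1/2}$.

The support function of $L([-1,1]^k)$ is $v\mapsto\frac1k\sum_i|\langle a_i,v\rangle|$. By the second and fourth moments, it lies between $\|v\|/\sqrt3$ and $\|v\|$. Now compose $f$ with $2(K+8)L$ in each argument, and multiply by $k/K^{O(1)}$. This shows that for $1$-smooth functions on $[-1,1]^k\times[-1,1]^k$, the problem is PPAD-hard even for some $\epsilon=\Omega(k)$, that is, with constant average error per coordinate.

## 5 Conclusion and open problems

Min-max optimization is PPAD-complete with three variables, and also at constant precision in high dimension. Several questions are not settled here. Theorem 1.3 concerns black-box reductions only, and it does not decide whether the two-variable problem lies in CLS. Theorem 1.5 leaves open the constant in the exponent, and the query complexity when $d_x$ and $d_y$ are very different. It would also be interesting to obtain hardness at constant precision for quadratic objectives on the hypercube and for two-team polymatrix games.

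## A Omitted proofs

### A.1 Proof from Section 2

*Proof of Lemma 2.1.* Let $E$ be a uniformly random Hamiltonian path starting at $0$. Its last vertex is the only solution. Let each query reveal both neighbors of a vertex, and count the output as a query.

After $k$ queries that miss the last vertex, the known edges split the vertices into at least $N-2k$ paths. Those that do not contain $0$ occur in uniformly random order. So the next query succeeds with probability at most $1/(N-2k-1)$. Summing over $k\le N/10$ gives less than $2/3$ for large $N$. $\square$

### A.2 Proof from Section 3

*Proof of Lemma 3.7.* We use the following observation. Let $Q$ be a nondegenerate quadratic form. Let $h\ge0$ be $C^1$, nonincreasing along rays from the origin, and positive at the origin. Then $Q\pm h$ has no critical zero. Indeed, at such a point $p$, Euler's identity gives $2h(p)=\langle\nabla h(p),p\rangle\le0$. So $h(p)=0$ and $\nabla h(p)=0$. This forces $p=0$, a contradiction.

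*Step 1: passing a planar saddle.* Let $\chi(a,b)=1-\sigma(a^2+b^2)$. The pictures $ab\pm\chi$ are regular, and their zero sets join four ends in the two possible ways. We claim that $ab-\chi\rightsquigarrow ab+\chi$ inside a fixed box.

Use Lemma 3.3 to straighten a piece of one zero arc of $ab-\chi$. Apply Proposition 3.6 there to add a negative disc in the adjacent positive region. The result is isotopic to the picture of Lemma 3.5 in which 1–2 is closed by an outer arc, and $3,4,5,0$ continue to the four ends.

Lemma 3.5 turns its zero set into the two arcs $5,0$ and $3,2,1,4$. This is the other pairing, so Lemma 3.3 proves the claim. Write the resulting deformation as $ab+j_t(a,b)$. The function $j_t$ is $O(1)$ and is supported in a fixed box.

*Step 2: adding a variable.* Let $Q=w^2+ab$. Choose a constant $C$ with $C^2\ge1+|ab|+|j_t|$ on the box. Let $\zeta(w)$ be a compactly supported cutoff, nonincreasing in $|w|$ and equal to $1$ for $|w|\le C$.

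Then $Q+\zeta(w)j_t(a,b)$ is a deformation. For $|w|\le C$, its $w$-derivative is $2w$, and Step 1 gives regularity when $w$ is close to $0$. For $|w|\ge C$, it is at least $1$ over the box and equals $Q$ elsewhere.

By scaling, $Q-h\rightsquigarrow Q+h$ inside any prescribed fixed neighborhood of the origin, for some $h$ as in the observation.

*Step 3: cancelling the zeros of $W_2$.* Let $U_\tau=(\xi_2^2-\tau)-i\xi_1$. The functions $W_2$ and $U_4$ have the same two nondegenerate zeros, $(0,\pm2)$, with the same orientations. Since $\mathrm{GL}_2^+(\mathbb R)$ is connected, a fixed local homotopy makes $W_2$ agree with $U_4$ near these zeros, keeping them nondegenerate and creating no others. After this homotopy, $W_2=U_4e^g$ on $B$ for a fixed function $g$.

Let $\chi_1$ be a cutoff supported in $B$ and equal to $1$ near $\{0\}\times[-2,2]$. As $\tau$ decreases from $4$ to $-1$, consider

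$$V_\tau=\big(\chi_1U_\tau+(1-\chi_1)U_4\big)e^g .$$

Its zeros are $(0,\pm\sqrt\tau)$ for $\tau\ge0$, and it has none for $\tau<0$. The function $V_{-1}$ has a logarithm that vanishes near $\partial B$. Scaling this logarithm to $0$ connects $V_{-1}$ to $1$ without zeros.

Put $\theta'=\theta-\operatorname{Im}g$. Where $\chi_1=1$, the picture $\operatorname{Re}(\overline{V_\tau}e^{i\theta})$ is a positive multiple of

$$(\xi_2^2-\tau)\cos\theta'-\xi_1\sin\theta' .$$

So the only critical zeros in the whole family occur at $\tau=0$, $\xi=0$ and $\theta'\in\{0,\pi\}$. Near the first of them, in the coordinates $(w,a,b)=(\xi_2,\xi_1,-\tan\theta')$, the picture is a positive multiple of $Q-\tau$. In this coordinate patch, replace $Q-\tau$ by the following three families in turn:

1. $Q-\tau-(1-\tau/4)h$, as $\tau$ goes from $4$ to $0$;
2. the deformation $Q-h\rightsquigarrow Q+h$ of Step 2, with $\tau=0$ held fixed;
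3. $Q-\tau+(1+\tau)h$, as $\tau$ goes from $0$ to $-1$.

The first and third families are regular by the observation. Make the opposite change near $\theta'=\pi$, so that all pictures remain odd under $\theta\mapsto\theta+\pi$. Reversing the whole deformation proves the lemma. $\square$

### A.3 Proof from Section 4

*Proof of Lemma 4.2.* There are constants $\gamma_1,\gamma_2>0$ such that, for every $m$, some binary linear code $\mathrm{Enc}$ has length $m$, dimension $\lceil\gamma_1m\rceil$, and polynomial-time encoding and decoding from $\lfloor\gamma_2m\rfloor$ errors [Jus72]. Intermediate lengths are handled by padding, and bounded lengths by decreasing the constants.

Split $v$ into $k=O(1+n/m)$ message blocks $v_1,\dots,v_k$. For a large constant $A$, set

$$p_v=m^{-1/2}\sum_{j=1}^kA^j\,\mathrm{Enc}(v_j),\qquad K=A^{k+1}.$$

Given a point within distance $5$ of $p_v$, decode the blocks from $j=k$ downward. Subtract the blocks already known and multiply by $\sqrt m\,A^{-j}$. The result is within $7\sqrt m/A$ of $\mathrm{Enc}(v_j)$. Rounding its coordinates therefore makes at most $196m/A^2\le\gamma_2m$ errors, which the code corrects. $\square$
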